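\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ceil}[1]{\left\lceil #1\right\rceil}
\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}
\newcommand{\Roulette}{\textsf{Roulette}}
\newcommand{\Martingale}{\textsf{Martingale}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\ko}{\kappa^{\circ}}

\title{Non-Mergeable Sketching for the Clustering Coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{global clustering coefficient}, or \emph{transitivity}, of a graph is the fraction of its two-edge paths that are closed by a third edge. It is a standard statistic in network analysis and a principal reason for counting triangles in streams. When the edges of an $n$-vertex graph arrive once, in arbitrary order, the known algorithms use $n^{\Omega(1)}$ space, even if the graph is connected and both its transitivity and the permitted error are constants.

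\bigskip

We show that polylogarithmic space is enough, provided that one gives up \emph{mergeability}. The tool is the inverse-probability martingale that Pettie, Wang, and Yin analyzed for cardinality estimation. There are three main results.
\begin{itemize}
\item We give a non-mergeable sketch, \Roulette, that estimates the transitivity to within $\pm\epsilon$ in one pass and $O(\epsilon^{-2}\log^3 n)$ bits, on every graph without isolated edges. For mergeable sketches and small constant $\epsilon$ the optimal size is $\tilde\Theta(n^{1/3})$.
\item We prove that \Roulette{} is optimal up to the factor $\log^3 n$. More generally, on graphs with at most $\rho$ times as many edges as two-edge paths, the one-pass space complexity is $\tilde\Theta(\rho/\epsilon^2)$.
\item Sivakumar asked in 2006 whether streaming algorithms for order-invariant functions can be replaced by sketches. Feldman et al.\ proved that they can, for total functions and deterministic algorithms. We show that with bounded error they cannot. There is a total Boolean function of $N$ records that takes $O(\log N)$ bits in a stream and $\Omega(N/\log^2N)$ bits in any mergeable sketch, even with shared randomness.
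\end{itemize}
\end{abstract}

\section{Introduction}\label{sect:intro}

Let $G$ be a simple graph with $m\geq1$ edges and $T$ triangles, whose vertices have names in $[n]$ and degrees $d_v$. A \emph{wedge} is a pair of edges with a common endpoint. We write
\[
W=\sum_v\binom{d_v}{2}\qquad\text{and}\qquad F=\sum_v d_v^2=2(W+m)
\]
for the number of wedges and the second moment of the degrees.

\begin{definition}
The \emph{\textbf{transitivity}} of a graph with $W>0$ is $\kappa=3T/W$. The \emph{\textbf{walk transitivity}} is $\ko=3T/(W+m)=6T/F$.
\end{definition}

Thus $\kappa$ is the probability that a uniformly random path of length two has adjacent ends, and $\ko$ is the same probability for a walk of length two. They differ by more than a constant factor only when most edges are \emph{isolated}, meaning that they touch no other edge. Indeed, if no edge is isolated then every edge lies in a wedge, so $m\leq 2W$. This covers all connected graphs on three or more vertices.

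In the \emph{\textbf{sequential}} setting each edge arrives once, in an arbitrary order that is fixed in advance, and the algorithm makes one pass. In the \emph{\textbf{distributed}} setting the input is split into parts that are summarized separately. In both settings the answer must be correct with probability $2/3$.

\begin{definition}\label{def:mergeable}
An \emph{\textbf{$r$-mergeable}} sketch of size $s$ maps each part of the input to $s$ bits, using a shared random string that is not charged to its size. For every input and every partition of it into $r$ parts, the answer is computed from the $r$ summaries and the random string.
\end{definition}

A sketch that is mergeable in the usual sense, where the sketches of two parts can be combined into a sketch of their union, is $r$-mergeable for every $r$. Linear sketches are an example.

With random access to $G$, one estimates $\kappa$ by sampling $O(\epsilon^{-2})$ wedges and testing whether they are closed. In a single pass the difficulty is that a wedge can be sampled only if its first edge was stored, and that edge may look no different from the others when it arrives. Consider a clique on $n^{1/3}$ vertices attached to a path through the remaining vertices. Its transitivity is constant, but only an $n^{-1/3}$ fraction of its edges lie in triangles. All the earlier one-pass bounds that we know of are $\Omega(n^{1/3})$ on this graph.

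Pettie, Wang, and Yin~\cite{PWY}, building on Cohen~\cite{Cohen15} and Ting~\cite{Ting14}, studied what a cardinality sketch gains by being non-mergeable. Their sketches keep a history-dependent estimate, which inverse-probability updates keep unbiased. The gain there is a constant factor. We apply the same principle to transitivity, where the gain turns out to be exponential.

\begin{itemize}
\item The \Roulette{} sketch with parameter $k$ occupies $O(k\log^3n)$ bits and gives strictly unbiased estimates of $T$ and $W$, each with variance at most $20W(W+m)/k$ (Theorem~\ref{thm:main}). It needs no degree bound and no prior estimate of $m$, $W$, or $T$. It follows that $O(\epsilon^{-2}\log^3n)$ bits suffice for $\ko\pm\epsilon$ on all graphs, and $O(\rho\epsilon^{-2}\log^3n)$ bits suffice for $\kappa\pm\epsilon$ when $m\leq\rho W$.
\item Every one-pass algorithm for these two tasks needs $\Omega(\epsilon^{-2})$ and $\Omega(\rho\epsilon^{-2})$ bits, respectively (Theorem~\ref{thm:optimal}). This determines the one-pass complexity of transitivity up to a factor $O(\log^3 n)$.
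\item For mergeable sketches and small constant error the complexity is $\tilde\Theta(n^{1/3})$ (Theorems~\ref{thm:merge-lb} and~\ref{thm:merge-ub}). The lower bound here is essentially due to Kallaugher, Kapralov, and Price~\cite{KKP18}. We also exhibit a total Boolean function for which the gap is $O(\log N)$ versus $\Omega(N/\log^2N)$ (Theorem~\ref{thm:total}).
\end{itemize}

\subsection{Prior Work: Mergeable Sketches}

Mergeable sketches for triangles usually hash the vertices and keep the edges selected by the hash values of their endpoints~\cite{PT12,KP17}. Bulteau, Froese, Kutzkov, and Pagh~\cite{BFKP16} combined this with wedge sampling to obtain $\tO(\sqrt m)$ space for graphs of constant transitivity, with deletions allowed. Kallaugher, Kapralov, and Price~\cite{KKP18} determined the sketching complexity of subgraph counting in bounded-degree graphs. For triangles it is $\tilde\Theta(m/T^{2/3})$, which exceeds the sequential bound $\tO(m/T)$ for such graphs.

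Whether mergeability is costly \emph{in general} is Sivakumar's question ``Sketching vs.\ Streaming''~\cite{IITK}. Feldman, Muthukrishnan, Sidiropoulos, Stein, and Svitkina~\cite{FMSSS10} converted every deterministic streaming algorithm for a total, order-invariant function into a mergeable sketch of comparable size. Their conversion extends to randomized algorithms that remain order-invariant after their coins are fixed. They showed that it fails for promise problems, and that it fails if the parts are denied shared randomness. The separation in~\cite{KKP18} also relies on a promise, namely the degree bound. To our knowledge, the case of total functions with bounded error and shared randomness had remained open.

\begin{table}[t]
\centering
\begin{tabular}{|l|l|l|}
\multicolumn{1}{l}{\textsc{Mergeable}}&\multicolumn{1}{l}{\textsc{Bits}}&\multicolumn{1}{l}{\textsc{Notes}}\\\hline
Sparsification \hfill\cite{BFKP16}&$\tO(\sqrt m)$&constant $\epsilon,\kappa$\\
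Vertex sampling \hfill Theorem~\ref{thm:merge-ub}&$\tO(n^{1/3})$&constant $\epsilon$\\
Lower bound \hfill\cite{KKP18}, Theorem~\ref{thm:merge-lb}&$\Omega(n^{1/3})$&$\epsilon<1/4$\\\hline
\multicolumn{3}{l}{\rule{0pt}{4.5mm}\textsc{Non-Mergeable}}\\\hline
Birthday paradox \hfill\cite{JSP13}&$\tO(\sqrt n)$&constant $\epsilon,\kappa$\\
Neighborhood sampling \hfill\cite{PTTW13}&$\tO(m\Delta/T)$&constant $\epsilon$\\
Vertex and edge sampling\quad\hfill\cite{JK21}&$\tO(m(\Delta_E+\sqrt{\Delta_V})/T)$&constant $\epsilon$\\
\Roulette \hfill\textbf{new}&$O(\epsilon^{-2}\log^3n)$&Corollary~\ref{cor:main}\\
Lower bound \hfill\textbf{new}&$\Omega(\epsilon^{-2})$&Theorem~\ref{thm:optimal}\\\hline
\end{tabular}
\caption{One-pass estimation of transitivity in graphs without isolated edges. Here $\Delta$ is the maximum degree, and $\Delta_E$ and $\Delta_V$ are the largest numbers of triangles on one edge and on one vertex. A tilde hides powers of $\log n$.}
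\label{tab:results}
\end{table}

\subsection{Prior Work: Non-Mergeable Sketches}

Wedge sampling is known to be efficient if the edges arrive grouped by vertex~\cite{Buriol06}, or if several passes are allowed~\cite{MVV16}. For one pass in arbitrary order, Jha, Seshadhri, and Pinar~\cite{JSP13} store enough random edges for some of them to form wedges. This takes $O(\sqrt n)$ words when $\kappa$ is constant and $W\geq m$.

Pavan, Tangwongsan, Tirthapura, and Wu~\cite{PTTW13} sample an edge, then a later adjacent edge, and then wait for the third. Jayaram and Kallaugher~\cite{JK21} gave a triangle counting algorithm that is optimal, up to logarithmic factors, in terms of $m$, $T$, $\Delta_E$, and $\Delta_V$; see Table~\ref{tab:results}. Those four parameters do not determine $W$, so their optimality does not conflict with our bound.

\subsection{Martingale Estimators}

The \Martingale{} transform~\cite{Cohen15,Ting14,PWY} adds $1/P$ to its estimate when the sketch changes state, where $P$ is the conditional probability of that change. It does not matter that $P$ depends on the sketch's own random history. The estimate is still unbiased, and~\cite{PWY} computes its variance from a one-step recurrence for the second moment.

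We use a multiplicative version. A stored edge that survives an eviction with probability $P$ has its weight multiplied by $1/P$. The new step is to let the weights of \emph{other} stored edges determine $P$, in a way that bounds the memory and leaves the second-moment recurrence solvable.

Several other ingredients are borrowed. Killing and reweighting samples is the ``Russian roulette'' of Monte Carlo simulation. Ahmed, Duffield, Willke, and Rossi~\cite{ADWR17} used martingale weights for adaptive edge sampling. Counting the occurrences that follow a sampled position is due to Alon, Matias, and Szegedy~\cite{AMS99}. Keeping a sample only while this count grows appears in~\cite{BO13,BKSV14}, and retention probabilities inversely proportional to age appear in~\cite{BDM02}. Our test for closed wedges is the one in~\cite{JSP13,PTTW13}.

\subsection{Organization}

Section~\ref{sect:roulette} defines \Roulette{} and states its guarantees. Section~\ref{sect:foundations} proves moment bounds for a general system of interacting weights, and Section~\ref{sect:analysis} uses them to bound the variance and memory of \Roulette. Section~\ref{sect:optimality} gives the sequential lower bound. Section~\ref{sect:mergeability} treats mergeable sketches and Sivakumar's question.

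\section{The Roulette Sketch}\label{sect:roulette}

\paragraph{Design Philosophy.}
An edge is worth keeping if many edges will follow it at the same vertex. We cannot know this in advance, so we store every edge briefly and group the stored edges into levels by the number of followers seen so far. Edges compete only within their own level. Low levels are busy, but a vertex has few edges in them at any one time. A vertex may have many edges in a high level, but few edges ever get that far. These two effects balance, and their product sums to $O(F)$.

\medskip

Fix an integer $k\geq1$. An edge $\{u,v\}$ has two \emph{half-edges}. The half-edge $(v,u)$ has \emph{anchor} $v$ and \emph{tip} $u$, and $(u,v)$ is the reverse. Each half-edge gives rise to $k$ \emph{tokens}. A token $a$ stores its half-edge, its level, and the following fields:
\begin{itemize}
\item an integer \emph{weight} $w_a$, initially $k$;
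\item a \emph{count} $c_a$ of the later edges at its anchor, initially $0$;
\item a \emph{witness} vertex, initially undefined, and a \emph{flag} $\phi_a\in\{0,1\}$, initially $0$.
\end{itemize}
The levels are numbered $0,\ldots,\floor{\log_2n}$. Weights change only when a token enters a level.

\begin{definition}[entering a level]\label{def:enter}
When token $b$ \emph{enters} level $\ell$, let $g=\ceil{w_b/k}$. Each token $a$ already in level $\ell$ independently survives with probability $w_a/(w_a+g)$, in which case its weight becomes $w_a+g$. Otherwise it is deleted. Then $b$ moves to level $\ell$ with its weight unchanged.
\end{definition}

When an edge $\{u,v\}$ arrives, the following rules are applied in order.
\begin{description}
\item[Rule 1.] Every token whose tip and witness are $u$ and $v$, in either order, sets its flag to $1$.
\item[Rule 2.] Every token $a$ anchored at $u$ increments $c_a$. Then, independently with probability $1/c_a$, it makes $v$ its witness and resets its flag to $0$. The same is done with $u$ and $v$ exchanged.
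\item[Rule 3.] For $\ell=\floor{\log_2n},\ldots,1$, in decreasing order, the tokens whose count has just become $2^\ell-1$ enter level $\ell$. They do so one at a time, in order of creation.
\item[Rule 4.] The $2k$ tokens of $(u,v)$ and $(v,u)$ are created and enter level $0$ one at a time.
\end{description}
The estimates are the following sums over the stored tokens:
\[
\hat W=\frac1{k^2}\sum_a w_ac_a,\qquad\qquad \hat T=\frac1{k^2}\sum_a w_ac_a\phi_a.
\]

\begin{theorem}\label{thm:main}
For every simple graph and every order of its edges, \Roulette{} has the following properties.
\begin{enumerate}
\item $\E(\hat W)=W$ and $\E(\hat T)=T$.
\item $\Var(\hat W)$ and $\Var(\hat T)$ are at most $20\,W(W+m)/k$.
\item With probability at least $1-1/n$, the sketch at all times consists of $O(k\log n\log(nk))$ tokens of $O(\log(nk))$ bits each.
\end{enumerate}
\end{theorem}
\begin{proof}
Parts 1 and 2 are Theorem~\ref{thm:variance}, and Part 3 is Theorem~\ref{thm:memory}.
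\end{proof}

\begin{cor}\label{cor:main}
Let $0<\epsilon<1$ and $\rho\geq1$. In one pass and with probability at least $0.9$, one can estimate
\begin{enumerate}
\item $\kappa$ to within $\pm\epsilon$ using $O(\rho\epsilon^{-2}\log^3n)$ bits, on every graph with $m\leq\rho W$;
\item $\ko$ to within $\pm\epsilon$ using $O(\epsilon^{-2}\log^3n)$ bits, on every graph.
\end{enumerate}
\end{cor}
\begin{proof}
Take $k=\ceil{10^5\rho/\epsilon^2}$. If $k>n^2$, store the adjacency matrix. Otherwise $n>300$, and we run \Roulette, aborting if it exceeds the bound of Theorem~\ref{thm:main}(3).

Both variances are at most $40\rho W^2/k$. By Chebyshev's inequality, each of $|\hat W-W|$ and $|\hat T-T|$ exceeds $\epsilon W/8$ with probability less than $0.03$. If neither does, then since $\kappa\leq1$,
\[
\left|\frac{3\hat T}{\hat W}-\kappa\right|=\frac{|3(\hat T-T)-\kappa(\hat W-W)|}{\hat W}\leq\frac{\epsilon W/2}{W/2}=\epsilon.
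\]
For Part 2, take $k=\ceil{10^5/\epsilon^2}$, count $m$ exactly, and return $3\hat T/(\hat W+m)$. The same calculation applies with $W+m$ in place of $W$.
\end{proof}

\paragraph{Implementation Considerations.}
\Roulette{} uses no hash functions and no random oracle. It only compares vertex names for equality, and each coin is used once and forgotten. Its probabilities are ratios of $O(\log(nk))$-bit integers, so they can be realized exactly by rejection sampling. An update takes expected time polynomial in $k$ and $\log n$. We have not optimized the constants, and we report no experiments.

\section{Foundations of Martingale Weights}\label{sect:foundations}

This section does not involve graphs. We isolate the rule of Definition~\ref{def:enter} and study it under an arbitrary fixed schedule.

\begin{definition}[weight process]\label{def:process}
A \emph{weight process} has a finite set of tokens, all of initial weight $k$, and a \emph{deterministic} sequence of rounds. A round consists of a token $b$ and a set $A$ of tokens \emph{at risk}, with $b\notin A$. In that round, let $g=\ceil{w_b/k}$. Independently for each $a\in A$ with $w_a>0$, the weight $w_a$ becomes $w_a+g$ with probability $w_a/(w_a+g)$, and becomes $0$ otherwise. All other weights are unchanged.
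\end{definition}

\begin{theorem}\label{thm:weights}
At every point of a weight process, $\E(w_a)=k$ for all $a$, and $\E(w_aw_{a'})=k^2$ for all $a\neq a'$. If $a$ is at risk in $R_a$ rounds, then at the end
\[
\E(w_a^2)\leq k^2+2kR_a.
\]
\end{theorem}
\begin{proof}
Consider one round $(b,A)$. Let $\mathcal H$ be the history before it, and let $w$ and $w'$ be the weights before and after. By construction $\E(w'_a\mid\mathcal H)=w_a$ for every $a$. The new weights are independent given $\mathcal H$, so $\E(w'_aw'_{a'}\mid\mathcal H)=w_aw_{a'}$ whenever $a\neq a'$. Hence $w_a$ and $w_aw_{a'}$ are martingales, which proves the first two claims.

Every weight is either $0$ or at least $k$, and therefore $g\leq2w_b/k$. For $a\in A$ we get
\[
\E\big((w'_a)^2\mid\mathcal H\big)=w_a(w_a+g)\leq w_a^2+\frac2k\,w_aw_b.
\]
Since $a\neq b$, the last term has expectation $2k$. So $\E(w_a^2)$ grows by at most $2k$ in each round where $a$ is at risk, and it is unchanged in the other rounds.
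\end{proof}

\begin{rem}
The process looks circular, since weights set the survival probabilities and those probabilities set the weights. What resolves this is that the variance added to $a$ in a round is bounded by a \emph{bilinear} expression in two different weights, and different weights are uncorrelated. In expectation a round therefore costs $O(k)$, whether $b$ is certainly present with a small weight or rarely present with a large one.
\end{rem}

\section{Analysis of \Roulette}\label{sect:analysis}

For the analysis, imagine that a deleted token stays in the sketch with weight $0$. It continues to update its count, witness, and flag, and to move between levels. When it enters a level we have $g=0$, so it affects no other token. It also contributes nothing to the estimates.

With this convention all $2mk$ tokens are present at the end. Their counts, their levels, and the order of all entries are determined by the stream alone. The weights thus form a weight process with one round per entry, where a token is taken to have weight $k$ until it is created. The coins of Rule~2 have no influence on the weights.

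\subsection{Bias and Variance}

\begin{lemma}\label{lem:risk}
For every vertex $v$, the tokens anchored at $v$ satisfy $\sum_aR_a\leq2k^2F$.
\end{lemma}
\begin{proof}
Rules 3 and 4 treat the levels in decreasing order. So whenever a token enters level $\ell$, all tokens in that level have counts in $[2^\ell-1,\,2^{\ell+1}-2]$. Distinct half-edges anchored at $v$ have distinct counts. Hence each entry into level $\ell$ puts at most $k2^\ell$ tokens anchored at $v$ at risk.

A token anchored at $u$ has count at most $d_u-1$, so it reaches level $\ell$ only if $d_u\geq2^\ell$. The number of entries into level $\ell$ is therefore at most $k\sum_{u:\,d_u\geq2^\ell}d_u$. Multiplying the two bounds and summing over the levels gives
\[
\sum_{a\text{ anchored at }v}R_a\;\leq\;k^2\sum_ud_u\sum_{\ell:\,2^\ell\leq d_u}2^\ell\;\leq\;2k^2\sum_ud_u^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:count}
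At the end of the stream, $\sum_ac_a=kW$ and $\sum_a\E(c_a\phi_a)=kT$, where the sums range over all $2mk$ tokens.
\end{lemma}
\begin{proof}
The half-edges anchored at $v$ have final counts $0,1,\ldots,d_v-1$, which sum to $\binom{d_v}2$. This gives the first identity.

Let $a$ belong to the half-edge $(v,u)$, and suppose $c_a>0$. Rule~2 is reservoir sampling, so the final witness $x$ is uniform among the $c_a$ vertices for which $\{v,x\}$ arrives after $\{v,u\}$. The final flag is $1$ exactly when $\{u,x\}$ is an edge that arrives after $\{v,x\}$. Thus $\E(c_a\phi_a)$ is the number of triangles whose first edge is $\{u,v\}$ and whose second edge contains $v$. Each triangle fits this description for exactly one half-edge.
\end{proof}

\begin{theorem}\label{thm:variance}
$\hat W$ and $\hat T$ are unbiased, and each has variance at most $10WF/k=20W(W+m)/k$.
\end{theorem}
\begin{proof}
Both estimates have the form $k^{-2}\sum_aw_aY_a$, with $Y_a=c_a$ or $Y_a=c_a\phi_a$. The variable $Y_a$ depends only on the coins that token $a$ uses in Rule~2. So the $Y_a$ are independent of each other and of the weights. Unbiasedness now follows from $\E(w_a)=k$ and Lemma~\ref{lem:count}.

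For $a\neq a'$, Theorem~\ref{thm:weights} gives $\E(w_aY_aw_{a'}Y_{a'})=k^2\,\E(Y_a)\E(Y_{a'})$, so the terms $w_aY_a$ are uncorrelated. There are $kd_v$ tokens anchored at $v$. By Theorem~\ref{thm:weights} and Lemma~\ref{lem:risk},
\[
\sum_{a\text{ anchored at }v}\E(w_a^2)\leq k^3d_v+4k^3F\leq5k^3F.
\]
These tokens have $0\leq Y_a\leq d_v-1$. The variance is therefore at most
\[
\frac1{k^4}\sum_a\E(w_a^2)\,\E(Y_a^2)\leq\frac{5F}k\sum_{v:\,d_v\geq1}(d_v-1)^2\leq\frac{10WF}k.\qedhere
\]
\end{proof}

\subsection{Memory}

\begin{theorem}\label{thm:memory}
With probability at least $1-1/n$, no level ever holds more than $6k(1+5\ln(nk))$ tokens of positive weight, and no weight ever exceeds $(nk)^5$.
\end{theorem}
\begin{proof}
Give each level its own supply of coins for Definition~\ref{def:enter}, with one independent uniform variable for each pair of an entry and a token at risk. By induction on $\ell$, the weights with which tokens enter level $\ell$ depend only on the coins of the levels below $\ell$.

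Fix $\ell$, and let $S$ be the sum of these entry weights over the whole stream. At most $2mk\leq n^2k$ tokens enter, each with expected weight $k$. By Markov's inequality,
\[
\Pr\big(S>(nk)^5\big)\leq(nk)^{-3}.
\]
Condition on any outcome of the lower levels' coins for which $S\leq(nk)^5$. Since $\ceil{w/k}\leq w$ for integers $w\geq0$, no weight in level $\ell$ ever exceeds $S$.

Now fix a moment just after an entry into level $\ell$. Let $y_1,\ldots,y_r$ be the positive entry weights so far, in order, and put $S_i=\sum_{j\geq i}y_j$. Whether the $i$th of these tokens has already moved to the next level is determined by the stream. If it has not, its survival probabilities telescope, and it has positive weight with probability
\[
\frac{y_i}{y_i+\sum_{j>i}\ceil{y_j/k}}\leq\frac{ky_i}{S_i}.
\]
These events are independent, because the conditioning fixes all the increments $\ceil{y_j/k}$. For $i<r$ we have $y_i/S_i=1-S_{i+1}/S_i\leq\ln(S_i/S_{i+1})$, while $y_r/S_r=1$. So the expected number of tokens of positive weight in the level is at most
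\[
\mu=k\big(1+5\ln(nk)\big).
\]
By the Chernoff bound, a sum of independent indicators with mean at most $\mu$ reaches $6\mu$ with probability at most $2^{-6\mu}\leq(nk)^{-20}$.

The population of a level increases only at its entries, of which there are at most $n^2k$. There are $1+\floor{\log_2n}\leq n$ levels. The total failure probability is at most $n\big((nk)^{-3}+n^2k(nk)^{-20}\big)\leq1/n$.
\end{proof}

\section{Optimality of \Roulette}\label{sect:optimality}

In the \textsc{Index} problem Alice holds $x\in\{0,1\}^N$, Bob holds $j\in[N]$, and Bob must output $x_j$ after one message from Alice. Success probability $2/3$ requires $\Omega(N)$ bits, even with shared randomness~\cite{KNR99}. Reductions from \textsc{Index} are standard in triangle counting; see, e.g.,~\cite{PTTW13}. Here we choose the instance so as to control the number of wedges.

\begin{theorem}\label{thm:optimal}
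Let $0<\epsilon\leq1/30$, $\rho\geq1$, and $n\geq\rho/\epsilon^2$.
\begin{enumerate}
\item A one-pass algorithm that estimates $\kappa$ to within $\pm\epsilon$ on all graphs with $m\leq\rho W$ uses $\Omega(\rho/\epsilon^2)$ bits.
\item A one-pass algorithm that estimates $\kappa$ or $\ko$ to within $\pm\epsilon$ on all connected graphs uses $\Omega(1/\epsilon^2)$ bits.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $t=\floor{1/(6\epsilon)}\geq5$.

For Part 1, let $N=\floor{\rho t^2/2}$. Alice inserts the edge $\{i,N+i\}$ for each $i$ with $x_i=1$, and sends the state of the algorithm to Bob. He joins $t$ new vertices to both $j$ and $N+j$. This uses $2N+t\leq n$ vertex names. The graph has
\[
T=tx_j,\qquad W=t^2+2tx_j,\qquad m\leq N+2t\leq\rho t^2\leq\rho W.
\]
So $\kappa=0$ if $x_j=0$, and $\kappa=3/(t+2)>2\epsilon$ if $x_j=1$. The estimate reveals $x_j$.

For Part 2, let $N=\floor{t^2/2}$, and let Alice also insert the path $1,2,\ldots,2N$. Her graph has maximum degree at most $3$. It has no triangle, because $N>2$ and so no three numbers from $\{\pm1,\pm N\}$ sum to zero. After Bob's edges the graph is connected, $T=tx_j$, and
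\[
W\leq6N+2\binom{t+3}2+t\leq6t^2,\qquad m\leq3N+2t\leq2t^2.
\]
So $\kappa=\ko=0$ if $x_j=0$, and $\kappa\geq\ko\geq3/(8t)>2\epsilon$ if $x_j=1$.
\end{proof}

\section{The Cost of Mergeability}\label{sect:mergeability}

\subsection{Mergeable Sketches for Transitivity}

The next theorem shows that no mergeable sketch comes close to \Roulette. Both the bound and the Fourier method are those of Kallaugher, Kapralov, and Price~\cite{KKP18}. We include a short proof of the case that we need.

\begin{theorem}[cf.~\cite{KKP18}]\label{thm:merge-lb}
A $3$-mergeable sketch that estimates $\kappa$ or $\ko$ with error less than $1/4$ has size $\Omega(n^{1/3})$, even on $2$-regular graphs.
\end{theorem}
\begin{proof}
Let $q$ be the largest even integer with $6q\leq n$, and assume that $q$ is large. Suppose there is such a sketch of size $s=\floor{q^{1/3}/60}$. (A smaller sketch can be padded.)

\emph{The instance.} The vertex set is $\{1,2,3\}\times[q]\times\mathbb F_2$. Let $\alpha,\beta,\gamma$ be independent uniform permutations of $[q]$. Given $\theta\in\mathbb F_2$, let $x,y,z\in\mathbb F_2^q$ be uniform subject to $x_i+y_i+z_i=\theta$ for all $i$. For every $i\in[q]$ and $e\in\mathbb F_2$,
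\begin{align*}
\text{part 1 contains }&\{(1,\alpha(i),e),\ (2,\beta(i),e+x_i)\},\\
\text{part 2 contains }&\{(2,\beta(i),e),\ (3,\gamma(i),e+y_i)\},\\
\text{part 3 contains }&\{(3,\gamma(i),e),\ (1,\alpha(i),e+z_i)\}.
\end{align*}
Each part is presented in sorted order. If $\theta=0$ the graph is a disjoint union of triangles, with $\kappa=1$ and $\ko=1/2$. If $\theta=1$ it is a disjoint union of hexagons, with $\kappa=\ko=0$. We can therefore fix the random string so that the laws of the triple of summaries under $\theta=0$ and $\theta=1$ are at total variation distance $D\geq1/3$.

\emph{Fourier expansion.} Write $\hat f(S)=\E_x\big(f(x)(-1)^{\sum_{i\in S}x_i}\big)$. Given the permutations, let $f_\mu(x)$, $g_\nu(y)$, and $h_\xi(z)$ indicate that the three summaries are $\mu$, $\nu$, and $\xi$. The triple $(\mu,\nu,\xi)$ has conditional probability
\[
\sum_{S\subseteq[q]}(-1)^{\theta|S|}\hat f_\mu(S)\hat g_\nu(S)\hat h_\xi(S).
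\]
Put $A_S(\alpha,\beta)=\sum_\mu|\hat f_\mu(S)|$, and define $B_S(\beta,\gamma)$ and $C_S(\gamma,\alpha)$ likewise. Then
\begin{equation}\label{eq:tv}
D\leq\sum_{|S|\text{ odd}}\E(A_SB_SC_S)\leq\sum_{|S|\text{ odd}}\sqrt{\E(A_S^2)\,\E(B_S^2)\,\E(C_S^2)}.
\end{equation}
The second step is Cauchy--Schwarz, applied first over $\gamma$ and then over $(\alpha,\beta)$.

\emph{Weight on one level.} Let $\ell$ be odd and $j=\min(\ell,q-\ell)$. Since $q$ is even, $j\geq1$. We claim that for all $\alpha,\beta$,
\begin{equation}\label{eq:level}
\sum_{|S|=\ell}A_S^2\leq M_j,\qquad\text{where }M_j=\begin{cases}(4s/j)^j&\text{if }j\leq s,\\2^s&\text{if }j>s.\end{cases}
\end{equation}
Let $p_\mu=\E_x(f_\mu)$, and ignore summaries with $p_\mu=0$. By Cauchy--Schwarz, $A_S^2\leq\sum_\mu\hat f_\mu(S)^2/p_\mu$. Parseval's identity now gives the bound $2^s$.

For $j\leq s$ we use Bonami's inequality~\cite{OD14}, which says that $\sum_S\delta^{|S|}\hat f(S)^2\leq\|f\|_{1+\delta}^2$ for real $f$ and $\delta\in[0,1]$. Apply it to $f_\mu$ if $j=\ell$. Otherwise apply it to $f_\mu(x)(-1)^{\sum_ix_i}$, which complements the sets $S$. Either way,
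\[
\sum_{|S|=\ell}\hat f_\mu(S)^2\leq\delta^{-j}p_\mu^{2/(1+\delta)}\leq\delta^{-j}p_\mu^{2-2\delta}.
\]
Take $\delta=j/(2s)\leq1/2$. By concavity $\sum_\mu p_\mu^{1-2\delta}\leq2^{2\delta s}=2^j$, and (\ref{eq:level}) follows. The same bound holds for $B_S$ and $C_S$.

\emph{Summation.} Part 1 is unchanged if the index $i$ is permuted simultaneously in $\alpha$, $\beta$, and $x$. Hence $\E(A_S^2)$ depends only on $\ell=|S|$, and is at most $M_j/\binom qj$. The other two parts behave in the same way. Substituting into (\ref{eq:tv}) and using $\binom qj\geq(q/j)^j$,
\[
D\leq2\sum_{j=1}^{q/2}\frac{M_j^{3/2}}{\binom qj^{1/2}}\leq2\sum_{j=1}^s\left(\frac{64s^3}q\right)^{j/2}+q\left(\frac{8s}q\right)^{s/2}\leq\frac2{49}+o(1).
\]
For the terms with $j>s$ we used $\binom qj\geq\binom qs$. This contradicts $D\geq1/3$.
\end{proof}

Vertex sampling attains this bound on bounded-degree graphs~\cite{KP17,KKP18}. For transitivity no degree bound is needed, because few triangles meet a vertex of high degree.

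\begin{theorem}\label{thm:merge-ub}
For every constant $\epsilon>0$, a linear sketch of $O(n^{1/3}\log^2n)$ bits estimates $\ko$ to within $\pm\epsilon$. It does the same for $\kappa$ on graphs without isolated edges.
\end{theorem}
\begin{proof}
Let $\eta$ be a sufficiently small constant multiple of $\epsilon$. Keep $m$, and keep the linear sketch of~\cite{AMS99} for the degree vector. The latter uses $O(\eta^{-2}\log n)$ bits and returns $\hat F=(1\pm\eta)F$ with probability $0.99$. For each rate $p=2^{-j}$ with $0\leq j\leq\ceil{\log_2n}$, sample the vertices $6$-wise independently at rate $p$. Keep a Reed--Solomon syndrome of the induced edge set, long enough to recover that set if it has at most $C\eta^{-12}n^{1/3}$ edges. Here $C$ is a large constant.

To answer, use the smallest rate $p\geq2\eta^{-6}\hat F^{-1/3}$, or $p=1$ if there is none. Estimate $T$ by $p^{-3}$ times the number of sampled triangles.

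Assume that $\hat F$ is accurate; it is independent of the vertex samples. From $F\geq m$ and $F\geq m^2/n$ we get $m\leq n^{1/3}F^{2/3}$. The expected number of sampled edges is thus $mp^2=O(\eta^{-12}n^{1/3})$, and recovery succeeds with probability $0.99$. If $p=1$ the count is exact, so suppose $p\geq\eta^{-6}F^{-1/3}$.

Call a triangle \emph{heavy} if it has a vertex of degree greater than $L=\eta^{-2}F^{1/3}$, and \emph{light} otherwise. There are at most $2\eta F$ heavy triangles, for the following reasons.
\begin{itemize}
\item A heavy triangle with a vertex of degree at most $\eta L$ is specified by a vertex $v$, a neighbor $u$ with $d_u\leq\eta d_v$, and a neighbor of $u$. There are at most $\sum_v\eta d_v^2=\eta F$ such choices.
\item At most $\eta^2F^{1/3}$ vertices have degree greater than $\eta L$, and they span at most $\eta^6F$ triangles.
\end{itemize}
So the heavy triangles contribute at most $4\eta F$ to the expected absolute error.

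A light triangle shares an edge with at most $3L$ triangles and a vertex with at most $3L^2$. The contribution of the light triangles therefore has variance at most
\[
T\big(p^{-3}+3Lp^{-2}+3L^2p^{-1}\big)\leq7\eta^2TF=O(\eta^2F^2).
\]
With probability $0.9$, we thus know both $T$ and $F$ to within $O(\eta F)$. This gives $\ko=6T/F$ to within $O(\eta)$. Without isolated edges $F\leq6W$, so it also gives $\kappa=3T/(F/2-m)$ to within $O(\eta)$.
\end{proof}

\subsection{Total Functions}

Corollary~\ref{cor:main} and Theorem~\ref{thm:merge-lb} separate streaming from sketching exponentially, for a natural statistic defined on all simple graphs. That task still allows approximate answers and assumes that no edge is repeated. We now remove both qualifications, at the price of an artificial function.

The construction does not use \Roulette. It combines the tagged records in the promise problem of~\cite{FMSSS10}, an addressing function in the style of~\cite{BGKL03,BJKS02}, and a polynomial fingerprint. The point is that the resulting promise can be \emph{checked} in the stream.

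\begin{definition}
Fix $r,K\geq2$, and let $M=K^r$ and $N=rM$. A \emph{record} is a tuple $(i,a,p,b)\in[r]\times[K]\times[K]^r\times\{0,1\}$, whose entries are its \emph{type}, \emph{tag}, \emph{position}, and \emph{bit}. A multiset of $N$ records is \emph{well formed} if it equals
\[
\big\{(i,a_i,p,X(p)) : i\in[r],\ p\in[K]^r\big\}
\]
for some tags $a_1,\ldots,a_r$ and some table $X:[K]^r\to\{0,1\}$. The function $\Phi_{r,K}$ equals $X(a_1,\ldots,a_r)$ on well-formed multisets and $0$ on all other multisets.
\end{definition}

The function $\Phi_{r,K}$ is total, Boolean, and order-invariant. A record has $O(\log N)$ bits.

\begin{theorem}\label{thm:total}
$\Phi_{r,K}$ has a one-pass algorithm that uses $O(\log N)$ bits, including its randomness, and errs with probability at most $1/N$. Every $r$-mergeable sketch for $\Phi_{r,K}$ has size $\Omega(K^{r-1}/r)$. This is $\Omega(\sqrt N)$ for $r=2$, and $\Omega(N/\log^2N)$ for $K=2$.
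\end{theorem}
\begin{proof}
\emph{The algorithm.} Count the records, and output $0$ if there are not exactly $N$. Store the tag $a_i$ of the first record of each type $i$, and output $0$ if a later record of that type has a different tag. The tags take $O(r\log K)=O(\log N)$ bits.

After reading the tag of a record, check whether all $r$ tags are now known and the record's position is $(a_1,\ldots,a_r)$. If so, save its bit. In a well-formed stream, consider the type whose first record comes last. All tags are known whenever a record of this type is checked, and one such record has position $(a_1,\ldots,a_r)$. So a bit is saved, and every saved bit equals $X(a_1,\ldots,a_r)$.

It remains to test that the stream is well formed. Identify the positions with $0,\ldots,M-1$, and put $e(i,p)=(i-1)M+p$. Define
\begin{align*}
P(\zeta)&=\sum_{\text{records}}\zeta^{e(i,p)}-\sum_{j=0}^{N-1}\zeta^j,\\
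Q(\zeta)&=\sum_{\text{records with }i\geq2}b\,\zeta^{e(i,p)}-\sum_{\text{records with }i=1}b\sum_{i'=2}^r\zeta^{e(i',p)}.
\end{align*}
The polynomial $P$ vanishes identically exactly when each pair $(i,p)$ occurs once. Given that, $Q$ vanishes identically exactly when all types carry the same table. Both have degree less than $N$ and coefficients of absolute value at most $N$.

Evaluate both at one random point modulo a prime in $[N^2,2N^2]$, updating the values record by record. Output the saved bit if there is one and both values are zero, and output $0$ otherwise. A well-formed stream is always answered correctly. Any other stream passes all the tests with probability at most $1/N$.

\emph{The lower bound.} Let $X$ be a uniformly random table, and let part $i$ consist of the records of type $i$. Given $X$ and the random string, the summary of part $i$ depends only on $a_i$. Let $\Lambda$ list these summaries for all $i\in[r]$ and all $a_i\in[K]$. If the sketch has size $s$, then $\Lambda$ has $rKs$ bits.

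From $\Lambda$ and the random string, each of the $K^r$ independent bits $X(a_1,\ldots,a_r)$ can be predicted with probability at least $2/3$. The random string is independent of $X$. By Fano's inequality and subadditivity of entropy,
\[
rKs\geq\big(1-H(1/3)\big)K^r,
\]
where $H$ is the binary entropy function.
\end{proof}

\begin{rem}
Theorem~\ref{thm:total} is consistent with the simulation of~\cite{FMSSS10}. Once the evaluation point is fixed, some malformed inputs pass the fingerprint test, and on these the output can depend on the order. Although each input is affected with probability at most $1/N$, this is enough to rule out any simulation by small sketches.
\end{rem}

\section{Conclusion}

Inverse-probability weights let a sketch base its evictions on its own random state without becoming biased. \Roulette{} uses this freedom to estimate the clustering coefficient in one pass with $\tilde\Theta(\epsilon^{-2})$ bits, on all graphs without isolated edges. Mergeable sketches need $\tilde\Theta(n^{1/3})$ bits for the same task at small constant error. With bounded error, streaming is exponentially stronger than mergeable sketching even for total Boolean functions.

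Two gaps remain. The sequential upper and lower bounds differ by a factor $O(\log^3n)$. For mergeable sketches we have not determined the dependence on $\epsilon$.

\begin{thebibliography}{99}
\small
\bibitem{ADWR17} N.~K. Ahmed, N.~Duffield, T.~L. Willke, and R.~A. Rossi. On sampling from massive graph streams. \emph{PVLDB}, 2017.
\bibitem{AMS99} N.~Alon, Y.~Matias, and M.~Szegedy. The space complexity of approximating the frequency moments. \emph{J. Comput. Syst. Sci.}, 58(1):137--147, 1999.
\bibitem{BGKL03} L.~Babai, A.~G\'al, P.~G. Kimmel, and S.~V. Lokam. Communication complexity of simultaneous messages. \emph{SIAM J. Comput.}, 2003.
\bibitem{BDM02} B.~Babcock, M.~Datar, and R.~Motwani. Sampling from a moving window over streaming data. In \emph{SODA}, 2002.
\bibitem{BJKS02} Z.~Bar-Yossef, T.~S. Jayram, R.~Kumar, and D.~Sivakumar. Information theory methods in communication complexity. In \emph{CCC}, 2002.
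\bibitem{BKSV14} V.~Braverman, J.~Katzman, C.~Seidell, and G.~Vorsanger. An optimal algorithm for large frequency moments using $O(n^{1-2/k})$ bits. In \emph{APPROX/RANDOM}, 2014.
\bibitem{BO13} V.~Braverman and R.~Ostrovsky. Approximating large frequency moments with pick-and-drop sampling. In \emph{APPROX/RANDOM}, 2013.
\bibitem{BFKP16} L.~Bulteau, V.~Froese, K.~Kutzkov, and R.~Pagh. Triangle counting in dynamic graph streams. \emph{Algorithmica}, 2016.
\bibitem{Buriol06} L.~S. Buriol, G.~Frahling, S.~Leonardi, A.~Marchetti-Spaccamela, and C.~Sohler. Counting triangles in data streams. In \emph{PODS}, 2006.
\bibitem{Cohen15} E.~Cohen. All-distances sketches, revisited: HIP estimators for massive graphs analysis. \emph{IEEE Trans. Knowl. Data Eng.}, 2015.
\bibitem{FMSSS10} J.~Feldman, S.~Muthukrishnan, A.~Sidiropoulos, C.~Stein, and Z.~Svitkina. On distributing symmetric streaming computations. \emph{ACM Trans. Algorithms}, 2010.
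\bibitem{JK21} R.~Jayaram and J.~Kallaugher. An optimal algorithm for triangle counting in the stream. In \emph{APPROX/RANDOM}, 2021.
\bibitem{JSP13} M.~Jha, C.~Seshadhri, and A.~Pinar. A space efficient streaming algorithm for triangle counting using the birthday paradox. In \emph{KDD}, 2013.
\bibitem{KKP18} J.~Kallaugher, M.~Kapralov, and E.~Price. The sketching complexity of graph and hypergraph counting. In \emph{FOCS}, 2018.
\bibitem{KP17} J.~Kallaugher and E.~Price. A hybrid sampling scheme for triangle counting. In \emph{SODA}, 2017.
\bibitem{KNR99} I.~Kremer, N.~Nisan, and D.~Ron. On randomized one-round communication complexity. \emph{Comput. Complexity}, 1999.
\bibitem{IITK} A.~McGregor, editor. Open problems in data streams and related topics. IITK Workshop on Algorithms for Data Streams, 2006.
\bibitem{MVV16} A.~McGregor, S.~Vorotnikova, and H.~T. Vu. Better algorithms for counting triangles in data streams. In \emph{PODS}, 2016.
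\bibitem{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem{PT12} R.~Pagh and C.~E. Tsourakakis. Colorful triangle counting and a MapReduce implementation. \emph{Inf. Process. Lett.}, 2012.
\bibitem{PTTW13} A.~Pavan, K.~Tangwongsan, S.~Tirthapura, and K.-L. Wu. Counting and sampling triangles from a graph stream. \emph{PVLDB}, 2013.
\bibitem{PWY} S.~Pettie, D.~Wang, and L.~Yin. Non-mergeable sketching for cardinality estimation. In \emph{ICALP}, 2021. arXiv:2008.08739.
\bibitem{Ting14} D.~Ting. Streamed approximate counting of distinct elements: beating optimal batch methods. In \emph{KDD}, 2014.
\end{thebibliography}

\end{document}
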